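\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Conjecture}[equation]{Conjecture}
\newtheorem{Question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[The KP equation in positive characteristic]{The KP equation in positive characteristic and a conjecture of Novikov}
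\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theta function of a complex Jacobian solves the KP equation. Novikov conjectured, and Shiota proved, that no other indecomposable principally polarized complex abelian variety has this property. We prove Novikov's conjecture over algebraically closed fields of every characteristic $p\geq 5$, and in characteristic $3$ for a suitably normalized form of the equation. We also show that it holds in families over a possibly non-reduced base. There are two steps. First we use the evenness of second order theta functions to obtain a vanishing statement for local cohomology classes. Then we combine this statement with descent along the Cartier operator to show that the obstructions to constructing a wave function are zero. In characteristic zero this is a short algebraic proof of Shiota's theorem.
\end{abstract}

\maketitle

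\section{Introduction}

Let $k$ be an algebraically closed field, and let $(X,\Theta)$ be a principally polarized abelian variety of dimension $g\geq 2$ over $k$. We assume throughout that it is indecomposable, that is, that $\Theta$ is irreducible. An invariant vector field $D_1\neq 0$ determines, up to an additive constant, a rational function $u$ on $X$ such that $u+2D_1^2\log\theta$ is regular for every local equation $\theta$ of $\Theta$. Krichever \cite{Kr1} showed that on a complex Jacobian one can choose invariant vector fields $D_1\neq 0$, $D_2$, $D_3$ for which $u$ solves the Kadomtsev--Petviashvili (KP) equation:
\begin{equation}\label{eq:KP}
3D_2^2u=D_1\left(4D_3u+6uD_1u-D_1^3u\right).
\end{equation}
Novikov conjectured the converse, and Shiota \cite{Sh} proved it over $\CC$. The equation is algebraic, so the conjecture can be posed over any field in which its coefficients are invertible.

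\begin{Conjecture}[Novikov's conjecture over $k$]\label{conj:novikov}
Suppose that $\operatorname{char}k\neq 2,3$. Then $(X,\Theta)$ is the Jacobian of a smooth curve if and only if \eqref{eq:KP} holds for some $D_1\neq0$, $D_2$, $D_3$.
\end{Conjecture}

We prove this conjecture (Theorem \ref{thm:main}). No assumption is made on the $p$-rank of $X$, on its abelian subvarieties, or on the size of the characteristic relative to $g$. We work with an equivalent form \eqref{eq:KPS} of the equation, and in that form the theorem also holds in characteristic $3$. We do not treat characteristic $2$.

\subsection{Some remarks}

The result holds scheme-theoretically. A family of solutions over a locally noetherian base on which $2$ is invertible is the Jacobian of a family of smooth pointed curves (Theorem \ref{thm:families}). So the equation admits no extra solutions even over rings with nilpotents. We have not found this statement in the literature, even over $\CC$.

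\subsubsection{Earlier proofs over $\CC$}
Further proofs of Shiota's theorem were given by Arbarello and De Concini \cite{AD2}, by Marini \cite{Ma}, and, in a stronger form, by Krichever \cite{Kr2}. The main difficulty in all of them comes from the part of $\Theta$ that is invariant under the flow of $D_1$. Arbarello, Codogni and Pareschi \cite{ACP} gave an algebro-geometric approach that depends on the reducedness of certain base loci. The required reducedness was recently established by Huang and Jiang \cite{HJ} and by Meng and Popa \cite{MP}, building on work of Chen \cite{Ch}.

These arguments are specific to characteristic zero. There, a subscheme that is invariant under $D_1$ is invariant under a nonzero abelian subvariety. In characteristic $p$ it need only be invariant under an infinitesimal group scheme, such as $\alpha_p$.

\subsubsection{The Schottky problem in characteristic $p$}
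The Matsusaka--Ran criterion holds in every characteristic \cite{Co}, but it requires a curve in $X$ to be given. See also \cite{MPo} for a characterization of Jacobians in arbitrary characteristic. Andreatta \cite{An} proved that for $p\neq2$ the Jacobian locus is an irreducible component of the small Schottky--Jung locus. For fixed $g$, Shiota's theorem and constructibility give Conjecture \ref{conj:novikov} outside an unspecified finite set of primes. We know of no stronger earlier result on the conjecture in positive characteristic.

\subsection{Our approach}

\subsubsection{Restricting to a scheme of codimension two}
Following Arbarello and De Concini \cite{AD1,AD2}, we consider the scheme $S\subset X$ defined by $\theta=D_1\theta=0$. We try to solve the auxiliary linear equation of KP order by order in a formal parameter. At each order we meet an obstruction, which is the restriction to $S$ of a section of $\cO(2\Theta)$. If all the obstructions vanish, then a version of the criterion of Gunning \cite{Gu} and Welters \cite{We} shows that $X$ is a Jacobian. In \S\ref{sec:wave} we carry out both steps, dividing only by $2$. This leaves the following question.

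\begin{Question}\label{q:obs}
Does the KP equation force every obstruction to vanish?
\end{Question}

\subsubsection{Parity and descent}
Every section of $\cO(2\Theta)$ is even. This classical fact was used by Huang and Jiang \cite[\S 3]{HJ} to study generic vanishing. We use it to prove that certain derivatives of local cohomology classes supported on $S$ are zero (Proposition \ref{prop:rigid}).

We apply this to the function $v=D_2\theta/D_1\theta$ on $\Theta$, which up to sign is the velocity of the poles of $u$ studied in \cite{Kr2}. In characteristic zero we find that $v$ has no poles along the troublesome components of $S$. In characteristic $p$ we find only that its polar part is a $p$-th power. However, the Cartier operator shows that the same argument applies to the $p$-th root, and so the polar part is zero after all (Theorem \ref{thm:velocity}). In \S\ref{sec:proof} we deduce that the answer to Question \ref{q:obs} is yes.

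\section{Preliminaries}

\subsection{Conventions}
From now on $k$ is algebraically closed of characteristic $p\neq2$, where $p=0$ is allowed. Let $A$ be an Artin local ring with residue field $k$. Only the case $A=k$ is needed before \S\ref{sec:families}.

Let $X$ be an abelian scheme of relative dimension $g\geq2$ over $A$. Let $\Theta$ be a relative effective divisor that defines a principal polarization and has irreducible, hence integral, closed fiber. Write $L=\cO(\Theta)$ and $\iota=-1_X$. After a translation we may assume that $\iota(\Theta)=\Theta$. The words \emph{even} and \emph{odd} refer to the action of $\iota^*$. Let $T$ be the module of invariant vector fields. Its elements commute with one another and anticommute with $\iota^*$.

The letter $\theta$ always denotes a local equation of $\Theta$. We write $\theta_D=D\theta$ for $D\in T$, and abbreviate $\theta_i=D_i\theta$, $\theta_{11}=D_1^2\theta$, and so on. We represent a local section $F$ of $L^m=\cO(m\Theta)$ by the regular function $\theta^mF$.

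\subsection{Theta functions of order one and two}\label{sec:facts}
We use the following standard facts. They pass from $k$ to $A$ by flatness.
\begin{enumerate}
\item We have $H^0(L)=A$, and $H^i(L^m)=0$ for $i,m>0$.
\item The functions $\theta_D$ define an odd section of $L|_\Theta$. The map $D\mapsto\theta_D$ is an isomorphism $T\to H^0(L|_\Theta)\cong H^1(\cO_X)$, namely the differential of the polarization.
\item Every element of $H^2(\cO_X)=\bigwedge^2H^1(\cO_X)$ is even.
\item Every function in $H^0(\cO(2\Theta))$ is even. Indeed, over $k$ this space is irreducible under the theta group \cite[\S 1]{Mu}, so it is spanned by the functions $\theta(z+a)\theta(z-a)/\theta(z)^2$.
\end{enumerate}

Let $D,D'\in T$. The local functions $\theta_{D'}/\theta$ define a class in $H^1(\cO_X)$, and $D$ kills this class because translations act trivially on $H^1(\cO_X)$. Hence there is a function $\wp_{DD'}\in H^0(\cO(2\Theta))$, unique up to a constant, such that
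\[
\wp_{DD'}+D(\theta_{D'}/\theta)\quad\text{is regular for every }\theta.
\]
We have $\theta^2\wp_{DD'}=\theta_D\theta_{D'}$ on $\Theta$. Up to a constant, $D''\wp_{DD'}$ is symmetric in $D,D',D''$.

\subsection{The theta divisor in codimension one}
In this subsection $A=k$. We need one result about the singularities of $\Theta$.

\begin{Theorem}[Koll\'ar, Hacon]\label{thm:lc}
The pair $(X,\Theta)$ is log canonical.
\end{Theorem}

For $p=0$ this is \cite[Theorem 17.13]{Ko}. For $p>0$, Hacon \cite{Ha} proves that $(X,c\Theta)$ is strongly $F$-regular for all rational $0<c<1$, and such pairs are log terminal by \cite{HW}.

Let $W\subset\Theta$ be an integral subvariety of codimension two in $X$. Write $\fm$ for the maximal ideal of $\cO_{X,W}$, and put $R=\cO_{\Theta,W}$. Let $\fn$ be the maximal ideal of $R$ and $\widetilde R$ its normalization. A \emph{branch} along $W$ is a discrete valuation of $k(\Theta)$ given by a maximal ideal of $\widetilde R$. We say that $D\in T$ is \emph{tangent} to $W$ if $D\fm\subset\fm$. For $D,D'\in T$ we have the derivation
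\[
\delta_{D,D'}=\theta_{D'}D-\theta_DD'
\]
of $R$.

\begin{Lemma}\label{lem:local}
Let $f,h\in k(\Theta)$.
\begin{enumerate}
\item[(a)] The Jacobson radical of $\widetilde R$ is $\fn$. Moreover, $f\theta_D\in R$ for all $D\in T$ if and only if $f\in\widetilde R$.
\item[(b)] If $h\,df$ is regular on all branches, then $h\,\delta_{D,D'}f\in R$ for all $D,D'$. If $\delta_{D,D'}f\in R$ for all $D,D'$, then $df$ has at most a simple pole on each branch.
\item[(c)] Let $D_1\neq0$. Then $\theta_{11}/\theta_1$ has at most a simple pole on each branch. It has no pole if $D_1$ is tangent to $W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Suppose that $\theta\in(a^2)+\fm^3$ for some generators $a,b$ of $\fm$. The monomial valuation with weights $3,2$ then has log discrepancy at most $5-6<0$, contradicting Theorem \ref{thm:lc}. Since $p\neq2$, either $\theta\notin\fm^2$ or the quadratic part of $\theta$ is nondegenerate. The assertions may be checked in the strict henselization, and they do not change when $\theta$ is multiplied by a unit. So we may assume that $\fm=(a,b)$, and that $\theta=a$ or $\theta=ab$.

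The functions $\theta_D$ generate $R$ in the first case and $\fn$ in the second, and (a) follows.

Consider the branch $a=0$. The vector fields $(D'a)D-(Da)D'$ generate its tangent module. On this branch $\delta_{D,D'}$ equals this vector field in the first case, and $b$ times it in the second. Together with (a), this gives (b).

For (c), write $a_1=D_1a$ and $a_{11}=D_1^2a$. On the branch $a=0$, the function $\theta_{11}/\theta_1$ equals $a_{11}/a_1$ or $a_{11}/a_1+2D_1b/b$. Choose $D'$ such that $D'a$ is a unit. Then $\delta=D_1-(a_1/D'a)D'$ is a regular vector field on the branch, and $a_{11}/a_1-\delta a_1/a_1$ is regular. So the pole is at most simple. If $D_1$ is tangent to $W$, then $a_1$ and $D_1b$ lie in $\fm$. In that case $\delta$ preserves the ideal $(b)$, and there is no pole.
\end{proof}

\section{Novikov's conjecture and the scheme $S$}

\subsection{The scheme $S$}
Fix $D_1,D_2\in T$, with $D_1$ nonzero on the closed fiber, and set $u=2\wp_{11}$. Let $S\subset\Theta$ be the zero scheme of $\theta_1$. Its ideal $I_S$ is locally generated by the regular sequence $\theta,\theta_1$. Thus $S$ is flat over $A$, is Cohen--Macaulay, and is stable under $\iota$. The functions $\theta_{11}$ define an even section of $L|_S$.

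\begin{Lemma}\label{lem:IS}
A function $P\in H^0(\cO(2\Theta))$ satisfies $\theta^2P|_S=0$ if and only if $P=\wp_{1D}+c$ for some $D\in T$ and $c\in A$.
\end{Lemma}

\begin{proof}
The condition says that $\theta^2P|_\Theta$ is $\theta_1$ times a section of $L|_\Theta$. Such a section is of the form $\theta_D$, and then $P-\wp_{1D}\in H^0(L)=A$.
\end{proof}

The equation that we will study is
\begin{equation}\label{eq:KPS}
\theta_2^2=\theta_{11}^2\qquad\text{in }H^0(S,L^2).
\end{equation}
Its relation to \eqref{eq:KP} is well known over $\CC$; see \cite{AD2}.

\begin{Lemma}\label{lem:equiv}
Let $A=k$ and $p\neq2,3$. Then \eqref{eq:KPS} holds if and only if \eqref{eq:KP} holds for some $D_3\in T$.
\end{Lemma}

\begin{proof}
Put $Q=6\wp_{22}-8\wp_{13}+D_1^2u-3u^2$. Equation \eqref{eq:KP} says that $D_1^2Q=0$. Locally $u+2q$ is regular, where $q=D_1(\theta_1/\theta)$, and
\[
\theta^2q=\theta\theta_{11}-\theta_1^2,\qquad
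\theta^2(D_1^2q+6q^2)=\theta\theta_{1111}-4\theta_1\theta_{111}+3\theta_{11}^2 .
\]
Hence $Q\in H^0(\cO(2\Theta))$, and $\theta^2Q|_S=6(\theta_2^2-\theta_{11}^2)$. If $Q$ has a pole of order $m\in\{1,2\}$, then $D_1^2Q$ has a pole of order $m+2$, because $m(m+1)\theta_1^2\neq0$ on $\Theta$. So \eqref{eq:KP} holds exactly when $Q$ is constant. Now apply Lemma \ref{lem:IS}.
\end{proof}

\subsection{The main theorems}

\begin{Theorem}\label{thm:main}
Let $(X,\Theta)$ be an indecomposable principally polarized abelian variety of dimension $g\geq 2$ over an algebraically closed field of characteristic different from $2$. Then $(X,\Theta)$ is the Jacobian of a smooth curve if and only if \eqref{eq:KPS} holds for some $D_1\neq0$ and $D_2$. In particular, Conjecture \ref{conj:novikov} is true.
\end{Theorem}

\begin{Theorem}\label{thm:families}
Let $B$ be a locally noetherian scheme on which $2$ is invertible. Let $X\to B$ be an abelian scheme of relative dimension $g\geq2$. Let $\Theta$ be a symmetric relative effective divisor that defines a principal polarization and has geometrically irreducible fibers. Suppose that \eqref{eq:KPS} holds for invariant vector fields $D_1,D_2$, with $D_1$ nonzero on every fiber. Then $(X,\Theta)$ is the polarized Jacobian of a smooth proper curve over $B$ that has a section.
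\end{Theorem}

The proofs are finished in \S\ref{sec:proof}. We dispose here of the classical implication.

\begin{Proposition}\label{prop:jac}
On a Jacobian over $k$, equation \eqref{eq:KPS} has a solution with $D_1\neq0$.
\end{Proposition}

\begin{proof}
Let $C$ be the curve. Identify $\Theta$ with $W_{g-1}\subset\Pic^{g-1}C$, so that $\iota$ becomes $N\mapsto K_C-N$. Choose $o\in C$ with $h^0(2o)=1$, and put $W=o+W_{g-2}$. Then $W\neq\iota W$, since equality would give $h^0(K_C-2o)\geq g-1$.

To second order, translation along the curve $C-o$ acts on functions as
\[
1+\eps D_1+\tfrac12\eps^2(D_1^2+D_2)
\]
for some $D_1\neq0$ and $D_2$. These translations move $W$ inside $\Theta$. Hence $W\subset S$, and $\theta_{11}+\theta_2=0$ on $W$. By parity, $\theta_{11}-\theta_2=0$ on $\iota W$. By Poincar\'e's formula $W$ and $\iota W$ each have degree $g!/2$, while $S$ has degree $g!$. So $S$ is the reduced union $W\cup\iota W$, and \eqref{eq:KPS} follows.
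\end{proof}

\section{Wave functions and the Gunning--Welters criterion}\label{sec:wave}

\subsection{The linear equation}
For a point $\zeta$ of $X$ with values in any $A$-algebra, put $\cL_\zeta=t_\zeta^*L\otimes L^{-1}$. The module $H^0(\cL_\zeta(\Theta))$ is generated by $\psi_\zeta=\theta(z+\zeta)/\theta(z)$.

A \emph{connection along} $D_i$ on a line bundle is an operator $\nabla_i$ with $\nabla_i(fs)=(D_if)s+f\nabla_is$. By the theorem of the square such connections exist on $\cL_\zeta$, and any two differ by a constant. So the triples $(\zeta,\nabla_1,\nabla_2)$ are parametrized by a $\mathbb G_a^2$-torsor $X^\natural\to X$, which is smooth over $A$. To such a triple we attach the operator
\[
H=\nabla_2-\nabla_1^2+u .
\]
Write a local section of $\cL_\zeta(\Theta)$ as $\psi=\phi/\theta$. With $q=D_1(\theta_1/\theta)$, we have
\[
\theta^2\nabla_i\psi=\theta\nabla_i\phi-\theta_i\phi,\qquad
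\theta^2(\nabla_1^2+2q)\psi=\theta\nabla_1^2\phi-2\theta_1\nabla_1\phi+\theta_{11}\phi .
\]
Therefore $H\psi$ is a section of $\cL_\zeta(2\Theta)$, and
\begin{equation}\label{eq:H}
\theta^2H\psi\equiv2\theta_1\nabla_1\phi-(\theta_2+\theta_{11})\phi\pmod\theta .
\end{equation}
Let $Z\subset X^\natural$ be the closed subscheme defined by $H\psi_\zeta=0$.

\subsection{A curve of solutions}
Over $\CC$, the points of $Z$ correspond to flexes of the Kummer variety, and the next statement is the criterion of Gunning and Welters \cite{Gu,We}. We give a proof that works over $k$.

\begin{Proposition}\label{prop:GW}
Let $A=k$, and suppose that the image of $Z$ in $X$ is infinite. Then $(X,\Theta)$ is the Jacobian of a smooth curve $C$, and the closure of this image contains an Abel--Jacobi embedding of $C$.
\end{Proposition}

\begin{proof}
The image is constructible, so it contains a dense open subset of an integral closed curve in $X$. Let $f\colon C\to X$ be the normalization of this curve. Let $(x,x')$ be the image under $f\times f$ of a geometric generic point of $C\times C$. Choose points of $Z$ above $x$ and $x'$, and put $\psi=\psi_x$ and $\psi'=\psi_{x'}$.

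The Wronskian $w=\psi\nabla_1\psi'-\psi'\nabla_1\psi$ has at most a double pole along $\Theta$. So does
\[
\nabla_1w=\psi\nabla_1^2\psi'-\psi'\nabla_1^2\psi=\psi\nabla_2\psi'-\psi'\nabla_2\psi .
\]
Since $2\theta_1\neq0$ on $\Theta$, the pole of $w$ is at most simple. Thus $w$ is a constant multiple of $\psi_{x+x'}$. Multiply this relation by $\theta(z)^2$, restrict it to $\theta(z+x)=0$, and replace $z$ by $z-x$. We find that the two nonzero sections
\begin{equation}\label{eq:two}
\theta(z+x'-x)\,\theta_1(z)\qquad\text{and}\qquad\theta(z-x)\,\theta(z+x')
\end{equation}
are proportional on $\Theta$.

Now view \eqref{eq:two} as sections on $\Theta\times C\times C$. Let $\cP=m^*L\otimes \mathrm{pr}_1^*L^{-1}\otimes \mathrm{pr}_2^*L^{-1}$, where $m$ is the addition map of $X$. By the theorem of the cube and the proportionality, the ratio of the two sections comes from a rational section $e$ of $(f\times f)^*\cP^{-1}$ on $C\times C$.

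Let $E\subset C\times C$ be a prime divisor that is not a fiber of a projection. We compute $\ord_Ee$ at the generic point of $\Theta\times E$. No nonzero translation preserves $\Theta$. So none of the four factors in \eqref{eq:two} vanishes there, unless $x'=x$ on $E$, that is, unless $E$ is the diagonal $\Delta$. Along $\Delta$ the first factor vanishes to order exactly one, because its normal derivative is $\theta_D$ for a nonzero tangent vector $D$ of $f(C)$. Hence
\[
(f\times f)^*\cP\cong\cO(-\Delta)
\]
modulo pullbacks from the two factors.

Line bundles on $C\times C$ modulo such pullbacks correspond bijectively to homomorphisms from the Jacobian $J$ of $C$ to its dual, and $\cO(-\Delta)$ corresponds to the canonical polarization \cite[\S 6]{Mi}. So the homomorphism $J\to X$ induced by $f$ pulls back $\Theta$ to the canonical principal polarization. It follows that $J$ is a polarized direct factor of $X$. Since $\Theta$ is irreducible, $J=X$.
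\end{proof}

\subsection{Formal wave functions}
Put $A_n=A[\eps]/(\eps^{n+1})$.

\begin{Definition}
A \emph{wave function of order $n$} is a point $(\zeta,\nabla_1,\nabla_2)\in X^\natural(A_n)$ that reduces to $(0,D_1,D_2)$ modulo $\eps$ and satisfies
\[
\eps H\psi_\zeta-2\nabla_1\psi_\zeta=0 .
\]
\end{Definition}

The point $(0,D_1,D_2)$ is a wave function of order $0$. Given a wave function of order $n-1$, choose any lift of it to $X^\natural(A_n)$. Then
\[
\eps H\psi_\zeta-2\nabla_1\psi_\zeta=\eps^nP\qquad\text{with }P\in H^0(X,\cO(2\Theta)).
\]
We call $s=\theta^2P|_S\in H^0(S,L^2)$ an \emph{obstruction}. In a local trivialization of $\cL_\zeta$, write $\theta\psi_\zeta=\phi=\sum\phi_j\eps^j$ with $\phi_0=\theta$. By \eqref{eq:H},
\begin{equation}\label{eq:rec}
\eps^n\theta^2P\equiv2\theta_1(\phi+\eps\nabla_1\phi)-\eps(\theta_2+\theta_{11})\phi\pmod\theta .
\end{equation}
In particular, locally on $S$,
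\begin{equation}\label{eq:obs}
s=-(\theta_2+\theta_{11})\,\phi_{n-1}.
\end{equation}

\begin{Lemma}\label{lem:lift}
Suppose that all obstructions vanish. Then there is a compatible system of wave functions of all orders with $\zeta\equiv-\eps D_1\pmod{\eps^2}$.
\end{Lemma}

\begin{proof}
Consider a lift as above. By Lemma \ref{lem:IS} we have $P=-2\wp_{1D}$ for some $D\in T$ and some choice of the constant in $\wp_{1D}$. The local functions $1+\eps^n\theta_D/\theta$ represent the section $\chi=\psi_{\eps^nD}$. By the definition of $\wp$, the rules $\nabla_i\chi=-\eps^n\wp_{iD}\chi$ define regular connections on $\cL_{\eps^nD}$. Tensor our lift with this line bundle and these connections. Nothing changes modulo $\eps^n$, and $P$ is replaced by $P+2\wp_{1D}=0$. For $n=1$ and the constant lift we have $P=u=2\wp_{11}$, so $D=-D_1$.
\end{proof}

\subsection{Reduction to the obstructions}

\begin{Proposition}\label{prop:reduction}
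Let $A=k$. If all obstructions vanish, then the conclusions of Proposition \ref{prop:GW} hold.
\end{Proposition}

\begin{proof}
Lemma \ref{lem:lift} gives a point of $X^\natural(k[[\eps]])$ with $\eps H\psi_\zeta=2\nabla_1\psi_\zeta$. Then
\[
(\zeta,\ \nabla_1+\eps^{-1},\ \nabla_2+\eps^{-2})
\]
is a $k((\eps))$-point of $Z$. Since $\zeta\notin X(k)$, the image of $Z$ contains a non-closed point of $X$. Being constructible, it is infinite.
\end{proof}

\section{Parity, local cohomology, and the Cartier operator}

\subsection{Classes supported on $S$}
Let $\cH=\cH^2_S(\cO_X)$ be the local cohomology sheaf. Since $X$ is Cohen--Macaulay, we have
\[
\HH:=H^0(X,\cH)=H^2_S(X,\cO_X),
\]
and a section of $\cH$ is determined by its germs at the generic points of $S$. Vector fields act on $\cH$, and the Leibniz rule holds. The natural map $\HH\to H^2(X,\cO_X)$ commutes with $T$ and with $\iota^*$.

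For a local section $s$ of $L^2|_S$, let $[s]\in\cH$ be the \v Cech class of $s/(\theta\theta_1)$. This does not depend on $\theta$, and it identifies $L^2|_S$ with the subsheaf $\mathcal{E}xt^2(\cO_S,\cO_X)$ of classes killed by $I_S$. Since $\iota^*D_1\theta=-D_1\iota^*\theta$, we have
\begin{equation}\label{eq:parity}
\iota^*[s]=-[\iota^*s].
\end{equation}

\begin{Proposition}\label{prop:rigid}
Let $\eta_1,\dots,\eta_r\in\HH$ be odd, and let $E_1,\dots,E_r\in T$. If $\sum E_i\eta_i$ is killed by $I_S$, then it is zero.
\end{Proposition}

\begin{proof}
Write $\sum E_i\eta_i=[s]$ with $s\in H^0(S,L^2)$. This class is even. Each $\eta_i$ maps to zero in $H^2(\cO_X)$, because that module is even. Hence so does $[s]$.

Consider the exact sequences
\[
0\to L|_\Theta\xrightarrow{\ \theta_1\ }L^2|_\Theta\to L^2|_S\to0,\qquad 0\to\cO_X\to L\to L|_\Theta\to0 .
\]
Up to sign, the image of $[s]$ in $H^2(\cO_X)$ is the image of $s$ under the two connecting maps. The second of these, $H^1(L|_\Theta)\to H^2(\cO_X)$, is injective because $H^1(L)=0$. So $s$ extends to $\Theta$. It then extends to $X$, again because $H^1(L)=0$. By \S\ref{sec:facts}(4), the section $s$ is even, and so $[s]$ is odd by \eqref{eq:parity}. A class that is both even and odd is zero.
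\end{proof}

\subsection{The velocity of the poles}
For the rest of this section we take $A=k$ and assume \eqref{eq:KPS}. Call an irreducible component $W$ of $S_{\mathrm{red}}$ \emph{special} if $\theta_{11}$ vanishes on it. By \eqref{eq:KPS}, this happens exactly when $\theta_2$ vanishes on it. The set of special components is stable under $\iota$. A \emph{special branch} is a branch of $\Theta$ along a special component.

\begin{Theorem}\label{thm:velocity}
The rational function $v=\theta_2/\theta_1$ on $\Theta$ has no pole on any special branch.
\end{Theorem}

We set up some notation for the proof. Let $W$ be a component of $S$, and let $f\in k(\Theta)$. Then $f/\theta$ is a polar part along $\Theta$. Let $\langle f/\theta\rangle_W$ be its boundary in the Cousin complex, an element of the stalk $\cH_W$. Concretely, if $f=f'/f''$ with $f',f''\in\cO_{X,W}$, it is the \v Cech class of $f'/(\theta f'')$. It is killed by $\theta$, and
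\begin{equation}\label{eq:zero}
\langle f/\theta\rangle_W=0\iff f\in\cO_{\Theta,W}.
\end{equation}
The boundary map is functorial for maps of abelian sheaves. In particular it commutes with vector fields.

Define a family $\alpha(f)$ of germs of $\cH^2_S(\Omega^1_X)$ at the generic points of $S$ by
\[
\alpha(f)_W=\begin{cases}\langle f\,d\theta/\theta\rangle_W&\text{if $W$ is special,}\\ 0&\text{otherwise.}\end{cases}
\]
Let $\alpha_D(f)$ be its contraction with $D\in T$. By Lemma \ref{lem:local}(a), $\alpha(f)$ depends only on the polar parts of $f$ on the special branches.

\begin{Definition}
A function $f\in k(\Theta)$ is \emph{admissible} if
\begin{enumerate}
\item[(i)] for every $D\in T$, the family $\alpha_D(f)$ is given by an odd element of $\HH$, and
\item[(ii)] $\ord(\theta_1f)\geq1$ on every special branch.
\end{enumerate}
\end{Definition}

\subsection{The proof of Theorem \ref{thm:velocity}}
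We show that $v$ is admissible, and that admissible functions have no poles on the special branches.

\begin{Lemma}\label{lem:adm}
The function $v$ is admissible.
\end{Lemma}

\begin{proof}
Condition (ii) holds because $\theta_2$ vanishes on the special components.

For (i), consider the class $[\theta_2\theta_D]\in\HH$, which is odd by \eqref{eq:parity}. It agrees with $\alpha_D(v)$ at the special components. Let $W$ be any other component. There $\theta_2$ and $\theta_{11}$ are units, so $d\theta$ and $d\theta_1$ are independent, and $\theta,\theta_1$ generate the maximal ideal of $\cO_{X,W}$. By \eqref{eq:KPS} we have $\theta_2=\pm\theta_{11}$ on $W$.

The subvariety $W$ has a cycle class $c_W\in H^2_W(X,\Omega^2_X)$, whose germ at the generic point of $W$ is, up to sign, the \v Cech class of $d\theta\wedge d\theta_1/(\theta\theta_1)$ \cite[\S 3.1]{CR}. Contracting $c_W$ with $D_1$ and $D$ gives an element of $\HH$ supported on $W$, with germ
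\[
\pm[\theta_{11}\theta_D]=\pm[\theta_2\theta_D].
\]
Subtracting these elements from $[\theta_2\theta_D]$, with the appropriate signs, we obtain an element of $\HH$ whose germs are $\alpha_D(v)$. Its germs show that it is odd.
\end{proof}

\begin{Lemma}\label{lem:df}
If $f$ is admissible, then $df$ has at most a simple pole on every special branch.
\end{Lemma}

\begin{proof}
For $D,D'\in T$, consider $\beta=D\alpha_{D'}(f)-D'\alpha_D(f)\in\HH$. Since $d\theta/\theta$ is closed, the germ of $\beta$ at a special component $W$ is
\[
\langle(\delta_{D,D'}f)/\theta\rangle_W .
\]
Its other germs are zero. So $\theta$ kills $\beta$. By (ii), the form $\theta_1\,df$ is regular on the special branches. By Lemma \ref{lem:local}(b) and \eqref{eq:zero}, $\theta_1$ also kills $\beta$. Proposition \ref{prop:rigid} now gives $\beta=0$. Thus $\delta_{D,D'}f\in\cO_{\Theta,W}$ for all $D,D'$, and we conclude by the second half of Lemma \ref{lem:local}(b).
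\end{proof}

\begin{Lemma}\label{lem:descent}
Suppose that $f$ is admissible and has a pole on some special branch. Then $p>0$, and there is an admissible $h$ such that $f-h^p$ is regular on all special branches.
\end{Lemma}

\begin{proof}
Consider a special branch with uniformizer $t$ on which $f=ct^{-n}$, where $c$ is a unit and $n\geq1$. Then
\[
df=t^{-n}dc-nc\,t^{-n-1}dt .
\]
This has at most a simple pole by Lemma \ref{lem:df}. So $p>0$ and $p\mid n$. In particular $n\geq2$, and therefore $dc\equiv0\pmod t$. Hence the residue of $c$ is a $p$-th power, and we can lower the order of the pole by subtracting a $p$-th power from $f$. This does not change $df$, so we may repeat. Thus the polar part of $f$ on each special branch is that of a $p$-th power. By weak approximation there is a single $h\in k(\Theta)$ such that $f-h^p$ is regular on all of them.

The poles of $h$ on these branches are no worse than those of $f$, and $\ord\theta_1\geq1$. So $h$ satisfies (ii).

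For (i), let $F$ be the absolute Frobenius of $X$, and consider the inverse Cartier operator
\[
C^{-1}\colon\Omega^1_X\longrightarrow F_*\Omega^1_X/d\cO_X .
\]
By Cartier's theorem \cite[Theorem 7.2]{Ka}, this is a locally split injection of locally free sheaves. It sends $h\,d\theta/\theta$ to the class of $h^p\,d\theta/\theta$. Hence $C^{-1}\alpha(h)$ is the image of $\alpha(h^p)=\alpha(f)$, and so it is given by a global section of $\cH^2_S(F_*\Omega^1_X/d\cO_X)$. Applying local retractions of $C^{-1}$, we obtain local sections of $\cH^2_S(\Omega^1_X)$ with germs $\alpha(h)$. They glue, because sections are determined by their germs.

Finally, all the $\alpha_D(f)$ are odd exactly when $\alpha(f)$ is fixed by $\iota^*$. The map $C^{-1}$ is injective on local cohomology and commutes with $\iota^*$. So $\alpha(h)$ is also fixed by $\iota^*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:velocity}]
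Suppose that some admissible function has a pole on a special branch. Choose one for which the largest order of such a pole is as small as possible. Lemma \ref{lem:descent} produces another for which this order is divided by $p$, a contradiction. So admissible functions have no such poles, and Lemma \ref{lem:adm} finishes the proof.
\end{proof}

\section{Vanishing of the obstructions}\label{sec:proof}

\subsection{Obstructions are invariant}
In this subsection $A$ is arbitrary.

\begin{Lemma}\label{lem:inv}
Assume \eqref{eq:KPS}, and let $s$ be an obstruction. Then $\theta_{11}s=0$ and $D_1[s]=0$. In particular, the annihilator of $s$ in $\cO_X$ is stable under $D_1$.
\end{Lemma}

\begin{proof}
By \eqref{eq:obs} and \eqref{eq:KPS} we have $(\theta_{11}-\theta_2)s=0$. The section $s$ is even, because it extends to $X$. Applying $\iota^*$ gives $(\theta_{11}+\theta_2)s=0$, and so $\theta_{11}s=0$. By the Leibniz rule,
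\[
\theta D_1[s]=-\theta_1[s]=0,\qquad\theta_1D_1[s]=-\theta_{11}[s]=0 .
\]
The class $[s]$ is odd, so $D_1[s]=0$ by Proposition \ref{prop:rigid}.
\end{proof}

\subsection{The proof of Novikov's conjecture}

\begin{proof}[Proof of Theorem \ref{thm:main}]
One implication is Proposition \ref{prop:jac}, and the last assertion follows from Lemma \ref{lem:equiv}. Assume \eqref{eq:KPS}. By Proposition \ref{prop:reduction} it is enough to show that every obstruction $s$ is zero. Since $S$ is Cohen--Macaulay, we may check this at the generic point of each component $W$. We use the notation of Lemma \ref{lem:local}, and put
\[
\rho=(\theta_2+\theta_{11})/\theta_1\in k(\Theta).
\]
By \eqref{eq:obs}, the germ of $s$ is the class of $-\theta_1\rho\,\phi_{n-1}$ in $R/\theta_1R$. There are three cases.

\emph{Case 1: $W$ is not special.} Then $\theta_{11}$ is a unit at $W$, and $s=0$ there by Lemma \ref{lem:inv}.

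\emph{Case 2: $W$ is special and $D_1$ is not tangent to $W$.} By Theorem \ref{thm:velocity} and Lemma \ref{lem:local}(c), $\rho$ has at most simple poles on the branches along $W$. Hence $\fn^2\rho\subset\fn\widetilde R\subset R$, and so $\fm^2s=0$. Choose $x\in\fm$ such that $D_1x$ is a unit. By Lemma \ref{lem:inv}, $s$ is killed by
\[
D_1^2(x^2)=2(D_1x)^2+2xD_1^2x,
\]
which is a unit.

\emph{Case 3: $W$ is special and $D_1$ is tangent to $W$.} By Theorem \ref{thm:velocity} and Lemma \ref{lem:local}(c) we have $\rho\in\widetilde R$, and so $\rho\fn\subset\fn$. We claim that $\phi_j\in\fm$ for $0\leq j\leq n-1$. This is clear for $\phi_0=\theta$. For $1\leq j\leq n-1$, the coefficient of $\eps^j$ in \eqref{eq:rec} gives
\[
\phi_j=\tfrac12\rho\,\phi_{j-1}-(\nabla_1\phi)_{j-1}\qquad\text{in }k(\Theta).
\]
Here $(\nabla_1\phi)_{j-1}$ is the sum of $D_1\phi_{j-1}$ and a combination of $\phi_0,\dots,\phi_{j-1}$ with regular coefficients. Since $D_1\fm\subset\fm$, the claim follows by induction. Thus $\rho\,\phi_{n-1}\in R$, and $s=0$ at $W$.
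\end{proof}

\subsection{Families}\label{sec:families}
In the setting of Theorem \ref{thm:families}, let $\Gamma\subset X$ be the subfunctor of points $\zeta$ such that
\[
(\theta_2+\theta_{11})(z)\cdot\theta(z+\zeta)=0\quad\text{on }S .
\]
Since $S$ is flat and projective over $B$, this is a closed subscheme, and its formation commutes with base change. It contains the zero section. We first describe its fibers, using standard facts about the varieties $W_d$.

\begin{Lemma}\label{lem:fiber}
Let $B=\Spec k$. Then $\Gamma$ is a smooth curve, and $(X,\Theta)$ is its Jacobian with $\Gamma\subset X$ an Abel--Jacobi embedding. At each generic point of $S$, the functions $D_1^j\theta$, $j\geq0$, generate the unit ideal.
\end{Lemma}

\begin{proof}
We have shown that all obstructions vanish. So the closure of the image of $Z$ contains an Abel--Jacobi curve $C$, and $C\subset\Gamma$ by \eqref{eq:H}.

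Next we show that $\theta_2+\theta_{11}\neq0$ on $S$. Otherwise $\theta_{11}=0$ on $S$ by parity, and the functions $\theta_{11}/\theta_1$ are regular on $\Theta$. Multiplying $\theta$ by a unit $c$ adds $2D_1c/c$ to them. So the class of $2D_1$ in $H^1(\cO_X)$ restricts to zero on $\Theta$. This is impossible, since $H^1(L^{-1})=0$.

Choose a component $W$ of $S_{\mathrm{red}}$ such that $\theta_2+\theta_{11}\neq0$ in $\cO_{S,W}$. Let $V$ be the scheme of points $\zeta$ with $W+\zeta\subset\Theta$. The annihilator of $\theta_2+\theta_{11}$ is contained in the ideal of $W$, so $C\subset\Gamma\subset V$.

Identify $\Theta$ with $W_{g-1}$. By Riemann--Roch, the points $z$ with $z+C\subset\Theta$ form a translate of $W_{g-2}$, which must be $W$. Riemann--Roch also shows that $V=C$ as sets. For a point $y\in C$, the tangent space of $V$ at $y$ consists of those $D$ for which $\theta_D$ vanishes on $y+W_{g-2}$. The conormal lines of $\Theta$ at general points of $y+W_{g-2}$ span the hyperplane $H^0(K_C-y)$. So this tangent space is the tangent line of $C$, and $V=\Gamma=C$ as schemes.

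Let $o\in C$ be the point $0\in\Gamma$. Then $W=o+W_{g-2}$, and $D_1$ is tangent to $C$ at $o$ because $\theta_1$ vanishes on $W$. Hence $N\in W_{g-1}$ lies in $S$ exactly when $N-o$ or $K_C-N-o$ is effective. That is, $S_{\mathrm{red}}=W\cup\iota W$. By Poincar\'e's formula $S$ has multiplicity at most $2$ along $W$, so $\fm^2\subset(\theta,\theta_1)$.

For a general effective divisor $E$ of degree $g-2$, the conormal space of $W$ at $o+E$ is $H^0(K_C-E)$. It has dimension $2$, while $h^0(K_C-E-o)=1$. So $D_1$ is not tangent to $W$. For $x\in\fm$ with $D_1x$ a unit, the unit $D_1^2(x^2)$ lies in the ideal generated by the $D_1^j\theta$. The same holds at $\iota W$ by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:families}]
We show that $\Gamma$ is flat over $B$. For this we may assume that $B=\Spec A$, where $A$ is Artin local with maximal ideal $\mathfrak a$ and algebraically closed residue field.

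By Lemma \ref{lem:inv}, an obstruction over $A$ is killed by all the $D_1^j\theta$. By Lemma \ref{lem:fiber} it therefore vanishes at the generic points of $S$, and so it is zero. Lemma \ref{lem:lift} now gives a point $\zeta\in X(A[[\eps]])$ with $\zeta\equiv-\eps D_1\pmod{\eps^2}$, and $\zeta$ lies in $\Gamma$ by \eqref{eq:rec}. The resulting map
\[
\widehat\cO_{\Gamma,0}\to A[[\eps]]
\]
is an isomorphism modulo $\mathfrak a$, because the closed fiber $C$ of $\Gamma$ is a smooth curve. Its target is flat over $A$, so it is an isomorphism. Thus $\Gamma$ is flat at $0$, and the surjections
\[
(\mathfrak a^i/\mathfrak a^{i+1})\otimes_k\cO_C\to\mathfrak a^i\cO_\Gamma/\mathfrak a^{i+1}\cO_\Gamma
\]
are injective near $0$. Their sources are free and $C$ is integral, so they are injective everywhere. Hence $\Gamma$ is flat.

Over the original base, $\Gamma\to B$ is therefore a smooth proper curve with a section. The homomorphism from its Jacobian to $X$ is an isomorphism of polarized abelian varieties on each geometric fiber. So it is an isomorphism, and it respects the polarizations by the rigidity of homomorphisms of abelian schemes.
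\end{proof}

\section{A question in characteristic two}

Equation \eqref{eq:KPS} has an analogue that makes sense over every field. Let $\zeta\colon\Spec k[\eps]/(\eps^3)\to X$ be a closed embedding supported at $0$, with tangent vector $D_1$. On $S$ we have
\[
\theta(z\pm\zeta)=\eps^2\theta^\pm
\]
for two sections $\theta^\pm$ of $L|_S$. If $p\neq2$, then $\theta^\pm=\frac12(\theta_{11}\pm\theta_2)$ for a suitable $D_2$, and \eqref{eq:KPS} becomes $\theta^+\theta^-=0$.

\begin{Question}
In characteristic $2$, does the equation $\theta^+\theta^-=0$ on $S$ imply that $(X,\Theta)$ is a Jacobian?
\end{Question}

Our proof does not apply there, since Proposition \ref{prop:rigid} depends on separating even classes from odd ones.

\end{document}
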